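\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem*{AIuse}{AI Usage Statement}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\newcommand{\GG}{\mathbb G}
\newcommand{\RR}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hn}{\widehat\nu}
\newcommand{\ba}{\mathbf a}
\newcommand{\hh}{\mathfrak h}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\II}{\mathcal I}
\newcommand{\UU}{\mathcal U}
\newcommand{\WW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
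\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[Isoperimetry in groups of Heisenberg type]{The Sharp Isoperimetric Inequality in Groups\\ of Heisenberg Type of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We solve the horizontal isoperimetric problem in all but finitely many groups of Heisenberg type, with centre of any dimension. Among all measurable sets, the minimizers are exactly the left translates and dilates of one convex body, which is radial in each of the two layers.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:main}
The isoperimetric problem in a Carnot group is to minimize horizontal perimeter at fixed Haar measure. Minimizers always exist \cite{LR}. For the Heisenberg group Pansu proposed a rotationally symmetric solution \cite{Pansu}. Ritor\'e and Rosales confirmed this for $C^2$ minimizers in $\mathbb H^1$ \cite{RR}, and Chen, Kao and Lien recently proved it without restriction in every $\mathbb H^n$ \cite{CKL1,CKL2}. Espinar and Mira settled the Riemannian problem in $\mathrm{Nil}_3$ \cite{EM}.

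All these groups have a one-dimensional centre. Their natural generalization is Kaplan's class of groups of Heisenberg type \cite{Kaplan}, which contains the quaternionic Heisenberg groups and groups with centres of every dimension. Franceschi and Monti studied the problem there for sets that are radial in the horizontal variable, and reduced it to an ordinary differential equation \cite{FM}. We remove the symmetry assumption in all but finitely many of these groups. To our knowledge, the minimizers were not previously known in any Carnot group whose second layer has dimension greater than one.

With a larger centre, the candidate has no closed formula and the geometry depends on a Clifford module. The second variation splits into a positive quadratic form and a linear term without a sign. The main difficulty is the linear term. We express it through conservation laws of the candidate, and then absorb it by a Poincar\'e inequality whose constant improves with the dimension.

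Let $J_1,\dots,J_k$ be skew-symmetric $m\times m$ matrices with $J_aJ_b+J_bJ_a=-2\delta_{ab}$. Repeated indices are summed, and $J_\omega=\omega_aJ_a$ for $\omega\in\RR^k$. The associated group of Heisenberg type is $\GG=\RR^m\times\RR^k$ with
\[
 (z,t)\cdot(z',t')=\bigl(z+z',\,(t_a+t_a'+\ip{J_az}{z'})_a\bigr).
\]
Its left-invariant frame and dilations are
\begin{gather*}
 X_i=\partial_{z_i}+(J_az)_iT_a,\qquad T_a=\partial_{t_a},\qquad
 [X_i,X_l]=2(J_a)_{li}T_a,\\
 \delta_\varrho(z,t)=(\varrho z,\varrho^2t).
\end{gather*}
The homogeneous dimension is $Q=m+2k$, and $|E|$ denotes Lebesgue measure. The horizontal perimeter $P_H(E)$ is the total variation of $(X_1\mathbf 1_E,\dots,X_m\mathbf 1_E)$. The Radon--Hurwitz bound gives $k\le2\log_2m+1$, and each $m$ admits only finitely many groups up to isometric isomorphism.

The candidate is
\begin{equation}\label{eq:ball}
 \Omega=\{|z|<1,\ |t|<\tau(|z|)\},\qquad
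 \tau(r)=\int_r^1\frac{\mu(x)x^2}{\sqrt{1-\mu(x)^2x^2}}\,dx,
\end{equation}
where the function $\mu$ and the constant $H$ are the solution, constructed in Lemma~\ref{lem:profile}, of
\begin{equation}\label{eq:ode}
 r\mu'+m\mu+(k-1)\frac{r\sqrt{1-\mu^2r^2}}{\tau}=H,\qquad\mu(1)=1.
\end{equation}
This equation says that $\partial\Omega$ has horizontal mean curvature $H$; it is a form of the equation in \cite{FM}. For $k=1$ one has $\mu\equiv1$, and $\Omega$ is the Pansu ball.

\begin{theorem}[Sharp isoperimetry]\label{thm:main}
There is an absolute constant $m_0$ with the following property. In every group of Heisenberg type with $m\ge m_0$, every measurable set $E$ with $0<|E|<\infty$ satisfies
\begin{equation}\label{eq:sharp}
 \frac{P_H(E)^Q}{|E|^{Q-1}}\ge\frac{P_H(\Omega)^Q}{|\Omega|^{Q-1}}.
\end{equation}
Equality holds if and only if $|E\triangle(\ba\cdot\delta_\varrho\Omega)|=0$ for some $\ba\in\GG$ and $\varrho>0$.
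\end{theorem}

The theorem covers every $k$, and in particular all but finitely many quaternionic Heisenberg groups. By the coarea formula it gives the sharp constant in the horizontal $L^1$ Sobolev inequality. We do not compute $m_0$, and our argument would give a very large value. The finitely many groups with $k\ge2$ and $m<m_0$, including the octonionic Heisenberg group, remain open.

A minimizer is approximated by sets that are stable for Riemannian perimeters. At each noncharacteristic boundary point, the normal determines a translate of $\partial\Omega$ through that point, and hence a centre $\ba$. Let $\EE$ be a weighted Dirichlet energy of $\ba$ and let $\VV$ be a weighted variance. Up to powers of $\log m$ and errors that vanish in the limit, we prove
\[
 \EE\le\sqrt{\VV\EE}+\EE/m,\qquad \VV\le\EE/m .
\]
Both quantities therefore tend to zero when $m$ is large. Section~\ref{sec:estimate} proves these estimates, Section~\ref{sec:selection} constructs the approximations, and Section~\ref{sec:rigidity} identifies the limit.

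The reconstruction of centres, the penalized functional with the profile subtracted, and the final identification of the limit are taken from Chen, Kao and Lien \cite{CKL1,CKL2,CKL3}. Testing stability with the dilation speed goes back to Barbosa and do Carmo \cite{BdC}, the use of the second derivative of the profile to Bavard and Pansu \cite{BP}, and selection by penalization to Cicalese and Leonardi \cite{CL}. The new ingredients are the expansion for arbitrary $k$ in Lemma~\ref{lem:expansion}, the conservation laws in Lemma~\ref{lem:currents}, and their combination with Lemma~\ref{lem:poincare}.

\begin{AIuse}
This paper was written by an AI system, with \cite{CKL1} as its starting point. It has not been refereed.
\end{AIuse}

\section{Centre reconstruction and the second-variation estimate}\label{sec:estimate}
From now on $m$ is large and $\ell=k-1$. The letters $C,c$ denote positive absolute constants, while $C_m$ may depend on the group. We write $A\lesssim B$ for $A\le C(\log m)^CB$. In particular $k\lesssim1$.

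\begin{lemma}[The radial profile]\label{lem:profile}
There is a convex complex neighbourhood $\mathbb D$ of $[0,1]$, independent of the group, on which \eqref{eq:ode} has a holomorphic solution, real on $[0,1]$, with
\[
 \sup_{\mathbb D}|\mu-1|\le Ck/m,\qquad m\le H\le m+Ck.
\]
The function $\gamma=r\sqrt{1-\mu^2r^2}/\tau$ and the quotients $\gamma/r$, $r/\gamma$ are holomorphic and bounded on $\mathbb D$. They differ by at most $Ck/m$ from their values for $\mu\equiv1$.
\end{lemma}
\begin{proof}
Let $\mu$ be holomorphic on $\mathbb D$, uniformly close to $1$, and such that $\mu(1)=1$. Put
\[
 p(r)=\frac{1-\mu^2r^2}{1-r},\qquad
 \mathsf t(r)=\int_0^1\Bigl(\frac{\mu r^2}{\sqrt p}\Bigr)\bigl(1-x(1-r)\bigr)\frac{dx}{\sqrt x}.
\]
Then $\tau=\sqrt{1-r}\,\mathsf t$ and $\gamma=r\sqrt p/\mathsf t$. For $\mu\equiv1$, both $p$ and $\mathsf t$ are positive on $[0,1]$. Choose $\mathbb D$ so thin that their real parts are bounded below on it.

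By the maximum principle, division by $1-r$ is bounded in the supremum norm on holomorphic functions vanishing at $1$. Hence $p$, $\mathsf t$ and $\gamma$ depend on $\mu$ in a Lipschitz way. The map
\[
 \mu\longmapsto1+\ell\int_0^1x^{m-1}\bigl(\gamma(x)-\gamma(rx)\bigr)\,dx
\]
therefore has Lipschitz constant at most $Ck/m$ and takes values within $Ck/m$ of $1$. Its fixed point is real on $[0,1]$ and solves \eqref{eq:ode} with $H=m+m\ell\int_0^1x^{m-1}\gamma\,dx$.
\end{proof}

For $0<r\le1$ define
\begin{gather*}
 s=\sqrt{r^{-2}-\mu^2},\qquad \beta=r\mu',\qquad \kappa=\mu r^2/\tau,\\
 f=\mu r^2+2\tau s,\qquad \chi=2\tau\mu-sr^2=(2\mu-\gamma)\tau .
\end{gather*}
Thus $\gamma=sr^2/\tau$ and $H=m\mu+\beta+\ell\gamma$. A dot denotes the operator $-sr\,d/dr$. Direct calculation gives
\begin{equation}\label{eq:dots}
 \begin{gathered}
 \dot\tau=\mu r^2,\quad\dot\mu=-s\beta,\quad\dot s=r^{-2}+\mu\beta,\quad
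 \dot\gamma=\kappa(\mu+\beta-\gamma)-s\gamma,\\
 \dot\chi=1-\beta f,\quad f\dot s-s\dot f=\mu+\beta,\quad
 \mu f-s\chi=1,\quad\gamma f+\kappa\chi=2.
 \end{gathered}
\end{equation}
Since $\kappa\to\infty$ as $r\to1$, the function $\mu+\beta-\gamma$ vanishes at $r=1$. For $\mu\equiv1$ we have $\tau=\frac12(\arccos r+r\sqrt{1-r^2})$, and so $\gamma\le1$. In general, Lemma~\ref{lem:profile} gives
\begin{equation}\label{eq:bounds}
 \begin{gathered}
 |\beta|\le Crk/m,\qquad cr\le\gamma\le\min\{Cr,\,1+Ck/m\},\\
 \chi\ge0,\qquad\mu f\ge1,\qquad c\le rf\le C.
 \end{gathered}
\end{equation}
As $\mu r$ increases, $\tau$ is concave and $\Omega$ is convex.

Let $\cA$ be the class of functions of $r$ that are holomorphic and bounded by an absolute constant on a fixed neighbourhood of $[0,1]$. It contains $\mu$, $\beta/r$, $\gamma/r$, $r/\gamma$, $rf$, $r^2s^2$ and $\dot\chi$. An element of $\cA$ vanishing at $r=1$ is $r^2s^2$ times another element. Finally, $r$ is a smooth decreasing function of $s^2\in[0,\infty)$, so all the quantities above are also functions of $s$.

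Let $\Sigma=\partial F$ be smooth near a noncharacteristic point. Let $d$ be the local solution of $\sum_i(X_id)^2=1$ that vanishes on $\Sigma$ and is positive outside $F$. Put
\[
 \nu=(X_id)_i,\qquad\omega=(T_ad)_a,\qquad S_a=T_a-\omega_a\nu .
\]
We identify horizontal vectors with elements of $\RR^m$ and differentiate them componentwise. The tangent space is spanned by $\nu^\perp\subset\RR^m$ and the $S_a$. Let $\Pi$ be the projection onto $\nu^\perp$, and let $(e_i)$ be an orthonormal basis of $\nu^\perp$.

The commutation relations give $\nu_iX_i\nu=2J_\omega\nu$. They also give, for $V\in\nu^\perp$,
\begin{equation}\label{eq:structure}
 V\nu=hV+\Pi J_\omega V,\qquad V\omega_a=\ip{B_a}V,\qquad
 S_a\nu=B_a-2\omega_aJ_\omega\nu,
\end{equation}
where $h$ is symmetric on $\nu^\perp$ and $B_a\in\nu^\perp$. The horizontal mean curvature is $\tr h$. The divergence of a horizontal tangent field with respect to the perimeter measure $\sigma_H$ is
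\begin{equation}\label{eq:div}
 \Div V=\ip{e_iV}{e_i}-2\ip V{J_\omega\nu}.
\end{equation}
In particular $\Div(J_a\nu)=-m\omega_a$.

We regard $U\otimes W$ as the map $V\mapsto\ip UVW$ from $\nu^\perp$ to $\RR^m$. Such maps carry the Hilbert--Schmidt product, and $\Div(U\otimes W)=(\Div U)W+UW$. With this convention, $\Div\Pi=-(\tr h)\nu-2J_\omega\nu$.

Set $s=|\omega|$ and evaluate $r,\mu,\tau,\dots$ at this value of $s$. Where $\omega\ne0$, put
\[
 \theta=\omega/s,\qquad J=J_\theta,\qquad Z=J\nu,\qquad
 \zeta=\mu+sJ,\qquad\bar\zeta=\mu-sJ .
\]
Then $\zeta\bar\zeta=r^{-2}$. Differentiating $|t|-\tau(|z|)$ shows that $\nu=\zeta z$ and $\omega=st/|t|$ on $\partial\Omega$. The point of $\partial\Omega$ with given data $(\nu,\omega)$ is therefore
\[
 (y,w)=(r^2\bar\zeta\nu,\ \tau\theta).
\]
It depends smoothly on $(\nu,\omega)$, also at $\omega=0$. Following \cite{CKL1,CKL3}, the centre of $(z,t)\in\Sigma$ is
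\begin{equation}\label{eq:centre}
 \ba=(z_0,t_0)=(z,t)\cdot(y,w)^{-1},\qquad\text{so that}\quad(z,t)\in\ba\cdot\partial\Omega .
\end{equation}

We also use
\[
 \hn=\bar\zeta y,\qquad Z_a=(J_a-\theta_aJ)\nu,\qquad Y_a=(J_a-\theta_aJ)y=r^2\zeta Z_a .
\]
The vectors $Z_a,Y_a$ are orthogonal to $\nu$ and $Z$. A subscript $\theta$ denotes the component of a vertical index along $\theta$, and $\perp$ denotes the remaining components. For $a\perp\theta$, the matrices $J_a$ and $J$ anticommute. All tensors that we integrate are smooth in $\omega$, so it suffices to check pointwise identities for $\omega\ne0$.

A superscript $0$ marks a derivative computed on $\partial\Omega$ at $(y,w)$. There,
\begin{equation}\label{eq:model}
 V^0y=V,\qquad V^0s=\dot s\ip ZV,\qquad V^0\theta_a=\ip{Y_a}V/\tau .
\end{equation}
It follows that
\begin{equation}\label{eq:modelh}
 h^0=\mu\Pi+(\mu+\beta)Z\otimes Z+\frac s\tau Y_a\otimes Y_a,\qquad
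 B_a^0=\dot s\theta_aZ+\frac s\tau Y_a,
\end{equation}
so that $\tr h^0=H$. Equations \eqref{eq:dots}, \eqref{eq:div} and \eqref{eq:model} also give
\begin{equation}\label{eq:modeldiv}
 \begin{gathered}
 \Div^0Z=\ell\kappa-ms,\qquad\Div^0Y_a=-\frac{\ell r^2}\tau\theta_a,\qquad\Div^0(JY_a)=0,\\
 \Div^0(\chi Z)=Q-1-Hf,\qquad
 \Div^0(\beta Z)=\frac{\ell r^2}\tau(s^2-\mu^2+\mu\gamma).
 \end{gathered}
\end{equation}
For the last formula, differentiate $\beta=H-m\mu-\ell\gamma$.

The deviation of $\Sigma$ from $\partial\Omega$ is measured by
\[
 \eta=h-h^0,\qquad b_a=B_a-B_a^0 .
\]
We identify vectors in $\nu^\perp$ with linear forms, and define for $V\in\nu^\perp$
\[
 DV=Vy-V,\qquad\Gamma_a(V)=Vw_a-\ip{J_ay}V,\qquad
 \Xi_a(V)=\Gamma_a(V)+\ip{J_ay}{DV}.
\]
Differentiating \eqref{eq:centre} gives
\begin{equation}\label{eq:centreD}
 Vz_0=-DV,\qquad Vt_{0,a}=-\Xi_a(V)-\ip{J_az_0}{DV}.
\end{equation}
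Differentiate $\nu=\zeta y$, $|y|=r$ and $w=\tau\theta$, and subtract the same identities on $\partial\Omega$. This yields
\begin{equation}\label{eq:eta}
 \begin{gathered}
 \eta V=\zeta DV+\frac{\dot\mu}{\dot s}b_\theta(V)y+b_a(V)J_ay,\\
 \ip{DV}y=-\frac{sr^2}{\dot s}b_\theta(V),\qquad
 \Gamma_\theta=\frac{\mu r^2}{\dot s}b_\theta,\qquad\Gamma_\perp=\frac\tau sb_\perp .
 \end{gathered}
\end{equation}
Consequently
\begin{equation}\label{eq:hn}
 \ip{DV}\hn=-s\,\Xi_\theta(V),\qquad
 \ip{DV}{J\hn}=\mu\,\Xi_\theta(V)-b_\theta(V)/\dot s .
\end{equation}

For $\eps>0$, let $g_\eps$ be the metric in which $X_i,\eps T_a$ are orthonormal. Let $P_\eps(F)$ be the total variation of $(X_i\mathbf 1_F,\eps T_a\mathbf 1_F)$, and let $\sigma_\eps$ be the corresponding measure. These are $\eps^k$ times the Riemannian perimeter and area, just as Lebesgue measure is $\eps^k$ times the Riemannian volume.

The derivatives $(X_id,T_ad)$ of the signed $g_\eps$-distance are denoted by $(\nu^\eps,\omega^\eps)$. They satisfy $|\nu^\eps|^2+\eps^2|\omega^\eps|^2=1$. At noncharacteristic points,
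\begin{equation}\label{eq:twonormals}
 (\nu^\eps,\omega^\eps)=\frac{(\nu,\omega)}{\sqrt{1+\eps^2s^2}},\qquad
 d\sigma_\eps=\sqrt{1+\eps^2s^2}\,d\sigma_H .
\end{equation}
Put $b_a^{\mathrm v}=(\eps S_1\omega_a,\dots,\eps S_k\omega_a)$. The energy density is
\begin{equation}\label{eq:e}
 e=r|\eta|^2+r^3\bigl(|b_\theta|^2+|b_\theta^{\mathrm v}|^2\bigr)+|b_\perp|^2+|b_\perp^{\mathrm v}|^2 .
\end{equation}
By \eqref{eq:eta},
\begin{equation}\label{eq:Dbound}
 |D|+|\Xi|\le C\sqrt{re},\qquad|\eta|+r|b|\le C\sqrt{e/r}.
\end{equation}

We call $(F_j)$ a \emph{stable sequence} if there are $\eps=\eps_j\to0$, constants $P,c_j>0$ and smooth functions $\hh_j$ on $\GG$ with the following properties.
\begin{enumerate}
\item[(S1)] $F_j\subset\{|z|+|t|\le C\log^2m\}$. Its perimeter is carried by a smooth hypersurface $\Sigma_j\subset\partial F_j$. There are Lipschitz functions $0\le\psi_i\le1$, compactly supported in $\Sigma_j$, with $\psi_i\to1$ pointwise and $\int|\nabla\psi_i|^2d\sigma_\eps\to0$.
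\item[(S2)] $P_\eps(F_j)\to P$, $P_H(F_j)\to P$ and $c_j\to H^2/((Q-1)P)$.
\item[(S3)] $\Sigma_j$ has $g_\eps$-mean curvature $\hh_j$, and $\hh_j\to H$ in $C^1_{\mathrm{loc}}(\GG)$.
\item[(S4)] For every $u\in C_c^\infty(\Sigma_j)$,
\[
 \mathcal B(u,u)+c_j\Bigl(\int u\,d\sigma_\eps\Bigr)^2\ge0,\qquad
 \mathcal B(u,u)=\int\bigl(|\nabla u|^2-(q+N\hh_j)u^2\bigr)d\sigma_\eps .
\]
Here $N$ is the outer $g_\eps$-unit normal, $A$ is the second fundamental form, and $q=|A|^2+\operatorname{Ric}(N,N)$.
\end{enumerate}

Let $\phi_R$ equal $1$ where $|\omega^\eps|\le\sqrt R$, vanish where $|\omega^\eps|\ge R$, and be affine in $\log|\omega^\eps|$ in between. For large $j$ its support is noncharacteristic. Define
\[
 \int^*g=\int_{\Sigma_j}\phi_R\,g\,d\sigma_H,\qquad
 \EE=\int^*e,\qquad\VV=\int^*\frac{|\ba|^2}r,
\]
where $|\ba|$ is the Euclidean norm. The group is fixed in all limits. The symbol $o(1)$ denotes a quantity with $\lim_{R\to\infty}\limsup_{j\to\infty}|o(1)|=0$.

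\begin{proposition}[Critical stability estimate]\label{prop:estimate}
There is $m_0$ such that the following holds for $m\ge m_0$. Every stable sequence, after left translation by a bounded sequence in $\GG$, satisfies
\[
 \int^*1=P+o(1),\qquad\EE+\VV=o(1).
\]
\end{proposition}

The rest of this section proves the proposition. We fix a stable sequence and usually omit the index $j$.

\subsection{Second variation and admissible normal speeds}
Apply (S4) to the functions $\psi_i$. Fatou's lemma gives $A\in L^2$, and hence $\nabla\nu^\eps,\nabla\omega^\eps\in L^2$. Multiplication by $\psi_i$ now extends (S4) to bounded, locally Lipschitz $u$ with $\nabla u\in L^2$. It also extends the divergence theorem to locally Lipschitz $L^2$ fields with integrable divergence.

For a pair $(\nu,\omega)$ with $|\nu|\le1$, put
\[
 y=r^2(\mu-J_\omega)\nu,\qquad w=\tau\theta,\qquad f=\ip y\nu+2\ip w\omega .
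\]
When $|\nu|=1$ this is the function $f$ defined earlier, namely the normal speed of $\partial\Omega$ under dilation. Define
\begin{equation}\label{eq:I}
 \II=\nabla(fy)\cdot(\nabla\nu-2J_\omega\nabla z)
 +2\bigl(\nabla(fw_a)-f\ip{J_ay}{\nabla z}\bigr)\cdot\nabla\omega_a-|\nabla f|^2 .
\end{equation}
We write $f_\eps,\II_\eps$ for the values obtained from $(\nu^\eps,\omega^\eps)$ and the $g_\eps$-gradient on $\Sigma$. We write $\II_0$ for the value obtained from $(\nu,\omega)$ and derivatives along $\nu^\perp$.

\begin{lemma}[Second variation formula]\label{lem:second}
On $\Sigma$,
\begin{equation}\label{eq:q}
 \Div_\Sigma(J_a\nu^\eps)=-m\omega^\eps_a,\qquad
 q\ge\frac{\hh^2}{m+k}-4(J_a\nu^\eps)\omega^\eps_a .
\end{equation}
Moreover, with a constant $\epsilon_j'\to0$,
\begin{equation}\label{eq:tested}
 \int\II_\eps\,d\sigma_\eps\le c_j\Bigl(\int f_\eps\,d\sigma_\eps\Bigr)^2+\epsilon_j'\int f_\eps\,d\sigma_\eps .
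\end{equation}
\end{lemma}
\begin{proof}
We drop the superscript $\eps$. The field $J_a\nu$ is tangent to the level sets of the distance $d$. Its surface divergence is therefore its ambient divergence, which equals $\tr(J_aJ_\omega)=-m\omega_a$.

Next, $q=-N\Delta d$, where $\Delta=\sum X_i^2+\eps^2\sum T_a^2$. Apply $\Delta$ to $|\nabla d|^2=1$ and use $[\Delta,X_l]=4(J_a)_{li}X_iT_a$. This gives
\[
 q=|\mathsf M|^2-4(J_a\nu)\omega_a,
\]
where $\mathsf M$ is the matrix of second derivatives of $d$ in the frame $(X_i,\eps T_a)$. Its trace is $\hh$, which proves \eqref{eq:q}.

The generators $K_l$ of left translations are Killing fields. Their normal speeds $u_l$ are the components of $(\nu-2J_\omega z,\omega)$, and they satisfy
\[
 \Delta_\Sigma u_l+(q+N\hh)u_l=K_l\hh .
\]
We have $f=v_lu_l$, where $v=\bigl(y,\ (2w_a+2\ip{J_az}y)_a\bigr)$. Test the equation for $u_l$ with $fv_l$ and sum over $l$:
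\[
 -\mathcal B(f,f)=\int\bigl(\nabla(fv_l)\cdot\nabla u_l-|\nabla f|^2+fv_lK_l\hh\bigr)d\sigma_\eps .
\]
In $\nabla(fv_l)\cdot\nabla u_l$ the terms containing $z$ undifferentiated cancel, and the first two terms of the integrand become \eqref{eq:I}. Since $v$ is bounded and $f>0$, properties (S3) and (S4) give \eqref{eq:tested}.
\end{proof}

\subsection{Second variation on \texorpdfstring{$f$}{f}}

\begin{lemma}[Expansion at the candidate]\label{lem:expansion}
At every noncharacteristic point,
\begin{gather}
 \II_0=Hf+2f\tr\eta+\Lambda_1+\QQ(\eta,b),\label{eq:expansion}\\
 \Lambda_1=(\mu+\beta)\Xi_\theta(Z)+\frac{fs}\tau\Xi_a(Y_a),\notag
\end{gather}
where $\QQ$ is a quadratic form satisfying
\begin{equation}\label{eq:coercive}
 \QQ(\eta,b)\ge c\bigl(r|\eta|^2+r^3|b_\theta|^2+|b_\perp|^2\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Expand the products in \eqref{eq:I}, using $\nabla z=\Pi$, $\nabla y=\Pi+D$ and $f=\ip y\nu+2\ip w\omega$. The terms containing $\nabla f$ add up to $-\nabla f\cdot(\ip D\nu+2s\Gamma_\theta)$. Since $\nu=\hn+2sJy$, equation \eqref{eq:hn} shows that the bracket equals $s\,\Xi_\theta$. Thus
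\[
 \II_0=f\bigl(\tr h+\ip{\nabla\nu-2J_\omega}D+2B_a\cdot\Gamma_a\bigr)-s\,\nabla f\cdot\Xi_\theta .
\]
On $\partial\Omega$ we have $V^0\nu=\zeta V+\dot\mu\ip ZVy+B_a^0(V)J_ay$. This formula and \eqref{eq:eta} give
\begin{align*}
 \ip{\nabla^0\nu-2J_\omega}D&=\ip{\bar\zeta}D+\dot\mu\ip{DZ}y+B_a^0\cdot(\Xi_a-\Gamma_a),\\
 \tr\eta&=\ip{\bar\zeta}D+\dot\mu\ip{DZ}y+B_a^0\cdot\Gamma_a .
\end{align*}
Hence the part of $\II_0$ that is linear in $(\eta,b)$ is
\[
 2f\tr\eta+fB^0_a\cdot\Xi_a-s\dot f\,\Xi_\theta(Z).
\]
By \eqref{eq:dots} and \eqref{eq:modelh}, this equals $2f\tr\eta+\Lambda_1$.

Put $g=(\mu+\beta)/\dot s$, so that $s\dot f/\dot s=f-g$. The quadratic part is
\[
 \QQ=f\ip\eta D+2f\,b_a\cdot\Gamma_a-(f-g)\,b_\theta\cdot\Xi_\theta .
\]
Solving \eqref{eq:eta} for $D$ gives $\Xi_\theta=r^2(\eta Z-\beta b_\theta/\dot s)$ and
\[
 \ip\eta D=\mu r^2|\eta|^2-r^4\Bigl(\mu^2-s^2+\frac{2\mu\beta s^2}{\dot s}\Bigr)\ip{\eta Z}{b_\theta}-r^2\ip{\eta Z_a}{b_a}.
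\]
Therefore
\begin{align*}
 \frac\QQ{fr^2}={}&\mu|\eta|^2+\frac{2\mu+\beta(1-g/f)}{\dot s}|b_\theta|^2+\frac2\gamma|b_\perp|^2\\
 &-\Bigl(2\mu r^2\Bigl(\mu+\frac{\beta s^2}{\dot s}\Bigr)-\frac gf\Bigr)\ip{\eta Z}{b_\theta}-\ip{\eta Z_a}{b_a}.
\end{align*}
Up to factors $1+O(k/m)$, the coefficients of $|\eta|^2$, $|b_\theta|^2$ and $-\ip{\eta Z}{b_\theta}$ are $1$, $2r^2$ and $r^2(2-1/f)$. Up to the same factors, the two mixed terms are bounded in absolute value by
\[
 \tfrac23|\eta|^2+\tfrac32r^2|b_\theta|^2+\tfrac38|b_\perp|^2 .
\]
Now \eqref{eq:bounds} gives \eqref{eq:coercive}.
\end{proof}

The next two lemmas control the region near the characteristic set. In their statements and proofs, $r$, $s$ and $\theta$ are evaluated at $\omega^\eps$ whenever they occur in a Riemannian expression. Put
\[
 \tilde e=r|\nabla\nu^\eps|^2+r^3|\nabla s|^2+s^2|\nabla\theta|^2 .
\]

\begin{lemma}[Riemannian errors]\label{lem:errors}
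For fixed $R$ and large $j$, on $\{|\omega^\eps|\le R\}$,
\begin{equation}\label{eq:errors}
 \begin{aligned}
 \II_\eps&=\II_0+\QQ(0,b^{\mathrm v})+O(\eps)(1+\tilde e),\\
 \tr\eta&=\hh-H+O(\eps)(1+\tilde e)^{1/2}.
 \end{aligned}
\end{equation}
The implied constants depend on $R$ and the group. On this set we also have
\[
 e\le C\tilde e+C_m/r,\qquad\tilde e\le Ce+C_m/r .
\]
On all of $\Sigma$, for large $j$,
\begin{equation}\label{eq:lower}
 \II_\eps\ge c\,\tilde e-C_m/r .
\end{equation}
\end{lemma}
\begin{proof}
On $\{|\omega^\eps|\le R\}$, the vectors $e_i,\eps S_a$ are orthonormal up to $O(\eps^2)$, and the factor in \eqref{eq:twonormals} is $1+O(\eps^2)$. By \eqref{eq:structure}, the derivatives $\eps S_a\nu$ and $\eps S_az$ are $O(\eps)(1+|B|)$. Up to the stated error, the directions $\eps S_a$ thus contribute only the part of \eqref{eq:I} that is quadratic in $\nabla\omega$. This part is $\QQ(0,b^{\mathrm v})$.

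Let $\Theta_a$ be the one-forms dual to $T_a$ in the frame $(X_i,T_a)$, restricted to $\Sigma$. Then $|\Theta_a|\le\eps$, and
\begin{equation}\label{eq:trace}
 \hh=\nabla\nu^\eps\cdot\nabla z+\nabla\omega_a^\eps\cdot\Theta_a,\qquad
 \ip{\nu^\eps}{\nabla z}=-\omega_a^\eps\Theta_a .
\end{equation}
The first identity gives the formula for $\tr\eta$. The comparison of $e$ and $\tilde e$ follows from \eqref{eq:structure} and \eqref{eq:modelh}. By Lemma~\ref{lem:expansion}, inequality \eqref{eq:lower} holds on any fixed bounded range of $s$.

It remains to treat large $s$. We drop the superscript $\eps$, use $\eps s\le1$, and let the $O$-constants depend on the group. Primes now denote $d/ds$. Write $\tau_0,\mu_0$ for the values at $r=0$, and
\[
 fy=\alpha\nu-J_\varsigma\nu,\qquad\alpha=f\mu r^2,\qquad\varsigma=fr^2\omega .
\]
Since $f=\mu r^2(1-\eps^2s^2)+2\tau s$, we have
\begin{gather*}
 f=2\tau_0s+O(r^2),\qquad f'=2\tau+O(r^4),\qquad\tau'=\mu_0r^4+O(r^5),\\
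 \alpha=2\tau_0\mu_0r+O(r^2),\qquad-C_mr^2\le\alpha'\le0,\qquad
 |\varsigma|=O(1),\qquad|\varsigma|'=O(r^3).
\end{gather*}
Using $\ip\nu{\nabla\nu}=-\eps^2s\nabla s$, the terms of \eqref{eq:I} that do not contain $\varsigma$ equal
\[
 \alpha|\nabla\nu|^2+\bigl(2f\tau'+f'(2\tau-f')-\eps^2s\alpha'\bigr)|\nabla s|^2
 +2f\tau s|\nabla\theta|^2+O\bigl(\sqrt{\tilde e/r}\bigr).
\]
For large $s$ the first three terms add up to at least $c\,\tilde e$.

Now consider the terms containing $\varsigma$. We have $|\nabla\varsigma|=O(r\sqrt{\tilde e})$ and $J_\varsigma\nabla\nu\cdot\nabla\nu=0$. These terms therefore equal
\[
 2|\varsigma|\bigl(s\,\nabla\nu\cdot\nabla z-\ip\nu{\nabla z}\cdot\nabla s\bigr)
 +O\bigl(\sqrt r\,\tilde e+\sqrt{\tilde e}\bigr).
\]
By \eqref{eq:trace}, the first bracket is $s\hh-s^2\nabla\theta_a\cdot\Theta_a=O(s+\sqrt{\tilde e})$. Young's inequality now gives \eqref{eq:lower} for $s$ larger than a constant depending on the group.
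\end{proof}

\begin{lemma}[Area bounds and integration by parts]\label{lem:area}
The integrals $\int(\tilde e+r^{-1})d\sigma_\eps$ are bounded in $j$, and
\begin{equation}\label{eq:tail}
 \int(1-\phi_R)r^{-1}d\sigma_\eps=o(1),\qquad\int^*1=P+o(1).
\end{equation}
Let $V$ be a smooth horizontal tangent field with $|V|\le C_m(1+\sqrt{re})$, whose divergence is integrable on the support of $\phi_R$. Then
\begin{equation}\label{eq:parts}
 \int^*\Div V=o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $g$ be a Lipschitz function of $s$ with $g(0)=0$. Integrating the divergence of $g\theta_aJ_a\nu^\eps$ and using \eqref{eq:q} gives
\begin{equation}\label{eq:flux}
 m\int sg\,d\sigma_\eps\le\int\bigl(|g'||\nabla s|+\sqrt k\,|g||\nabla\theta|\bigr)d\sigma_\eps .
\end{equation}
Put $W=\int r^{-1}d\sigma_\eps$ and $\widetilde\EE=\int\tilde e\,d\sigma_\eps$. Both are finite for each $j$. Take $g=rs$ and use $r^{-1}=rs^2+r\mu^2$. For large $j$ this gives
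\[
 W\le CP+\frac Cm\sqrt{kP\widetilde\EE}.
\]
We have $f_\eps\le C/r$ and $c_j\le Cm/P$. Thus \eqref{eq:tested} and \eqref{eq:lower} imply
\[
 c\,\widetilde\EE\le C_mW+\frac{Cm}PW^2
 \le C_m\Bigl(P+\sqrt{P\widetilde\EE}\Bigr)+\frac{Ck}m\widetilde\EE .
\]
The last term is absorbed, so $\widetilde\EE$ and $W$ are bounded.

Next, $|\nabla\phi_R|\le C\sqrt{\tilde e/r}/\log R$, and $|\nabla\theta|\le\sqrt{\tilde e/R}$ where $\phi_R<1$. Taking $g=1-\phi_R$ in \eqref{eq:flux} proves the first part of \eqref{eq:tail}. The second follows from (S2) and $\sigma_H\le\sigma_\eps$. Finally,
\[
 |V||\nabla\phi_R|\le C_m(\tilde e+r^{-1})/\log R,
\]
which proves \eqref{eq:parts}.
\end{proof}

By Lemmas~\ref{lem:errors} and \ref{lem:area}, the quantities $\EE$ and $\VV$ are bounded, uniformly in $R$ as $j\to\infty$. Moreover, for each fixed $R$,
\begin{equation}\label{eq:traceeta}
 \int^*(\tr\eta)^2\longrightarrow0 .
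\end{equation}

Equations \eqref{eq:div} and \eqref{eq:modeldiv} give
\begin{equation}\label{eq:Lambda2}
 \Div(\chi Z)=Q-1-Hf+\Lambda_2,\qquad
 \Lambda_2=\frac{\dot\chi}{\dot s}b_\theta(Z)+\frac\chi\tau\Gamma_a(Z_a),
\end{equation}
and $|\Lambda_2|\le C\sqrt{ke}$. Put $\Lambda=\Lambda_1-\Lambda_2$.

\begin{lemma}[Critical cancellation]\label{lem:critical}
We have
\[
 c\,\EE\le-\int^*\Lambda+\frac{Ck}m\EE+o(1).
\]
\end{lemma}
\begin{proof}
Put $x=\int^*\Lambda_2$. By \eqref{eq:parts} and \eqref{eq:Lambda2},
\[
 H\int^*f=(Q-1)P+x+o(1).
\]
By (S2) and \eqref{eq:tail}, the right side of \eqref{eq:tested} is therefore
\[
 (Q-1)P+2x+\frac{x^2}{(Q-1)P}+o(1).
\]
For the left side, apply \eqref{eq:lower} to $(1-\phi_R)\II_\eps$, and apply \eqref{eq:errors} and Lemma~\ref{lem:expansion} to $\phi_R\II_\eps$. In view of \eqref{eq:tail} and \eqref{eq:traceeta}, the left side is at least
\[
 (Q-1)P+x+\int^*\Lambda_1+c\,\EE+o(1).
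\]
Subtract these two expressions and use $x^2\le CkP\EE$.
\end{proof}

\subsection{The linear term}
Call a smooth scalar, vector or matrix function $U(\nu,\omega)$ \emph{tame} if, in operator norms,
\[
 |U|+|\partial_\nu U|+r^{-1}|\partial_\omega U|\lesssim1 .
\]
Put $\xi=r\omega$. Then $\nu$, $\xi$, $J_a$ and the elements of $\cA$ are tame, and so is $y/r=(\mu r-J_\xi)\nu$. A sum of $\lesssim1$ tame terms is tame, as is a product of boundedly many tame factors. Define
\begin{gather*}
 K_a=\tfrac12[J_\omega,J_a]\nu=sJZ_a,\\
 R_a'=\tfrac12[J_\xi,J_a],\qquad R_a''=|\xi|^2J_a-\xi_aJ_\xi .
\end{gather*}
The matrices $R'_a,R''_a$ are tame and skew, with $R_a'\nu=rK_a$ and $R_a''\nu=|\xi|^2Z_a$.

\begin{lemma}[Conservation laws]\label{lem:currents}
There are a tensor $\UU$ and horizontal tangent fields $\WW_a$, depending only on $(\nu,\omega)$, such that
\begin{equation}\label{eq:currents}
 \Lambda=\ip\UU D+\Xi_a(\WW_a),\qquad\Div^0\UU=0,\qquad\Div^0\WW_a=0 .
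\end{equation}
The tensor $\UU$ is a sum of $\lesssim1$ terms of the forms $R\Pi$ and $R\nu\otimes\widetilde R\nu$. Here $R,\widetilde R$ are tame matrix functions of $\omega$, and $R$ is skew in the second form. Moreover
\[
 \WW_a=2|\xi|^2K_a+R_a(\omega)\nu
\]
with $R_a$ tame and skew.
\end{lemma}
\begin{proof}
\emph{Decomposition.} By \eqref{eq:dots} we have $\mu\dot\chi+s\beta\chi=\mu-\beta$. Hence \eqref{eq:hn} gives
\[
 \ip{DZ}{(\dot\chi J-\beta\chi)\hn}=(\mu-\beta)\Xi_\theta(Z)-\frac{\dot\chi}{\dot s}b_\theta(Z).
\]
Since $Z_a=\bar\zeta Y_a$, it follows that $\Lambda=\ip{\UU_0}D+\Xi_a(\WW_a')$, where
\[
 \UU_0=Z\otimes(\dot\chi J-\beta\chi)\hn+\frac\chi\tau Z_a\otimes Y_a,\qquad
 \WW_a'=2\beta\theta_aZ+\frac{fs-\chi\bar\zeta}\tau Y_a .
\]
We have $fs-\mu\chi=2\tau(s^2-\mu^2+\mu\gamma)$. Thus \eqref{eq:modeldiv} gives $\Div^0\WW'_a=0$.

Put $\Pi'=\Pi-Z\otimes Z$. Since $\eta$ is symmetric, $\ip\eta{J\Pi'}=0$. By \eqref{eq:eta}, this identity reads
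\begin{equation}\label{eq:gauge}
 0=\ip{\UU_1}D-\frac s\tau\Xi_a(JY_a),\qquad
 \UU_1=J\bar\zeta\,\Pi'+\frac s\tau JY_a\otimes Y_a .
\end{equation}
We shall add a multiple of \eqref{eq:gauge} to remove the divergence of $\UU_0$.

\emph{Divergences.} From $\Div^0\Pi=-H\nu-2sZ$ and $Z^0Z=-(2\mu+\beta)\nu$ we obtain
\[
 \Div^0\Pi'=-(m-2)\bar\zeta\nu-\ell Jy/\tau .
\]
Let $\alpha=\alpha_1(s)+\alpha_2(s)J$ and $\bar\alpha=\alpha_1-\alpha_2J$. Using \eqref{eq:model}, $J_aY_a=-\ell y$ and $\theta_aY_a=0$, we get
\begin{align*}
 \Div^0(\alpha\Pi')&=-(m-2)\alpha\bar\zeta\nu-\ell\alpha_1Jy/\tau,\\
 \Div^0(\alpha Y_a\otimes Y_a)&=-\ell\bar\alpha y-\ell\alpha_1r^2Jy/\tau .
\end{align*}
In particular $\Div^0\UU_1=-(m-2)r^{-2}J\hn$.

Next, $Z^0\hn=-\beta J\hn$ and $y=r^2\zeta\hn$. With \eqref{eq:modeldiv} and $s\kappa=\mu\gamma$, the two terms of $\UU_0$ have divergences
\begin{gather*}
 -\chi\Div^0(\beta Z)\,\hn+\bigl(\Div^0(\dot\chi Z)+\beta^2\chi\bigr)J\hn,\\
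 \chi\Div^0(\beta Z)\,\hn-\ell\chi\kappa(2s+\kappa)J\hn .
\end{gather*}
The components along $\hn$ cancel. Hence $\Div^0\UU_0=(m-2)s\lambda J\hn$, where
\[
 (m-2)\lambda=\frac{\ddot\chi}s-m\dot\chi+\beta^2\frac\chi s-2\ell\kappa\chi
 +\ell\mu\gamma\,\frac{\dot\chi-\kappa\chi}{s^2}.
\]
The functions $\ddot\chi/s$, $\chi/s$ and $\kappa\chi=\mu r^2(2\mu-\gamma)$ belong to $\cA$. At $r=1$ we have $\dot\chi-\kappa\chi=\gamma-\mu-\beta=0$. Therefore $\lambda\in\cA$. Set
\[
 \UU=\UU_0+\lambda sr^2\UU_1,\qquad\WW_a=\WW_a'-\lambda\gamma sJY_a .
\]
By \eqref{eq:model}, functions of $s$ have zero derivative on $\partial\Omega$ in directions orthogonal to $Z$. Together with \eqref{eq:gauge}, this proves \eqref{eq:currents}.

\emph{Tameness.} We have $sJY_a=(\mu rR'_a-R''_a)\nu$, and
\begin{align*}
 \UU_0&=(2\mu-\gamma)J_a\nu\otimes J_ay+(\gamma-\mu-\beta)Z\otimes Jy
        +\Bigl(1-\frac{2\beta}\gamma\Bigr)J_\xi\nu\otimes\frac yr,\\
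 sr^2\UU_1&=(|\xi|^2+\mu rJ_\xi)\Pi+J_\xi\nu\otimes\frac yr+\gamma\,sJY_a\otimes J_ay,\\
 \WW_a'&=2|\xi|^2K_a+2\beta J_a\nu+(\mu f\gamma+\gamma-2\mu-2\beta)Z_a+\mu r\gamma R_a'\nu .
\end{align*}
The coefficients of $Z\otimes Jy$ and $Z_a$ belong to $\cA$ and vanish at $r=1$, so they are divisible by $|\xi|^2$ in $\cA$. Every term therefore has the stated form.
\end{proof}

The term $2|\xi|^2K_a$ grows like $1/r$ and is not tame. In the next proof we remove it with a field that is divergence free on every hypersurface.

\begin{lemma}[Estimate of the linear term]\label{lem:linear}
If $|z|+|t|\lesssim1$ on $\Sigma$, then
\[
 \Bigl|\int^*\Lambda\Bigr|\lesssim\sqrt{\VV\EE}+\frac\EE m+o(1).
\]
\end{lemma}
\begin{proof}
Here $|\ba|\lesssim1$. Hence \eqref{eq:centreD} and \eqref{eq:Dbound} give $|\nabla\ba|\lesssim\sqrt{re}$ along $\nu^\perp$.

For a horizontal tangent field $U(\nu,\omega)$, formula \eqref{eq:div} gives
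\begin{equation}\label{eq:deltadiv}
 \Div U-\Div^0U=\tr(\Pi\,\partial_\nu U\,\eta)+\ip{\partial_{\omega_a}U}{b_a}.
\end{equation}
For tame $U$ this is $\lesssim\sqrt m\,|\eta|+r|b|$. If $U=R(\omega)\nu$ with $R$ skew, the trace term vanishes.

For the two types of terms in $\UU$, the part of $\Div-\Div^0$ involving $\eta$ is $-(\tr\eta)R\nu$ and $\widetilde R\eta R\nu$, respectively. So
\[
 |\Div\UU|\lesssim|\tr\eta|+\sqrt{e/r}.
\]
Since $D=-\nabla z_0$, equations \eqref{eq:parts} and \eqref{eq:traceeta} give
\begin{equation}\label{eq:lin1}
 \Bigl|\int^*\ip\UU D\Bigr|=\Bigl|\int^*\ip{z_0}{\Div\UU}\Bigr|+o(1)\lesssim\sqrt{\VV\EE}+o(1).
\end{equation}

By \eqref{eq:centreD},
\[
 \Xi_a(\WW_a)=-\WW_at_{0,a}-\ip{J_az_0}{D\WW_a}.
\]
As $|\WW_a|\lesssim1/r$, the integral of the last term is $\lesssim\sqrt{\VV\EE}$. It remains to estimate $\int^*\WW_at_{0,a}$.

Write $U\wedge W=U\otimes W-W\otimes U$. For horizontal tangent fields $U,W$ and any function $\varphi$,
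\[
 \Div\bigl((W\varphi)U-(U\varphi)W\bigr)
 =\bigl(\Div(U\wedge W)+\ip{U\wedge W}{J_b}T_b\bigr)\varphi .
\]
The vector field on the right is tangent. It is divergence free, because the left side integrates to zero for every compactly supported $\varphi$. By linearity the same statements hold for every skew tensor on $\nu^\perp$. We apply them to
\[
 M_a=J_\xi\nu\wedge R_a'\nu+\frac2{m-2}\Pi R_a''\Pi .
\]
We have
\[
 \ip{Z\wedge JZ_a}{J_b}=-2(\delta_{ab}-\theta_a\theta_b),\qquad
 \ip{\Pi J_a\Pi}{J_b}=(m-2)\delta_{ab}.
\]
Therefore $\ip{M_a}{J_b}=0$. So $\Div M_a$ is a horizontal, tangent, divergence-free field, and \eqref{eq:parts} gives
\begin{equation}\label{eq:null}
 \int^*(\Div M_a)\,t_{0,a}=o(1),
\end{equation}
where $\Div M_a$ acts on $t_{0,a}$ as a derivation.

We compute this field from \eqref{eq:structure} and \eqref{eq:div}. Modulo terms linear in $\nabla\xi$ with tame coefficients,
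\begin{align*}
 \Pi\Div(J_\xi\nu\wedge R'_a\nu)&=-(m-1)|\xi|^2K_a+\Pi(R_a'hJ_\xi\nu-J_\xi hR_a'\nu),\\
 \Pi\Div(\Pi R_a''\Pi)&=3|\xi|^2K_a+(h-\tr h)R_a''\nu .
\end{align*}
Thus
\[
 \Div M_a=-m'|\xi|^2K_a+L_a,\qquad m'=m-1-\frac6{m-2},
\]
where $L_a$ is linear in $h$, $\tr h/(m-2)$ and $\nabla\xi$, with tame coefficients. In particular $|L_a-L_a^0|\lesssim|\eta|+r|b|$.

The field $L_a^0$ is tame. Indeed, \eqref{eq:modelh} gives
\begin{align*}
 h^0&=\mu\Pi+\gamma\,\Pi J_a\tfrac yr\otimes\Pi J_a\tfrac yr+(\mu+\beta-\gamma\mu^2r^2)Z\otimes Z,\\
 \nabla^0\xi_a&=\gamma\,\Pi J_a\tfrac yr+\mu r(\mu+\beta-\gamma)\theta_aZ,
\end{align*}
and in both lines the last coefficient vanishes at $r=1$.

Now write
\[
 \WW_a=\widetilde\WW_a-\frac2{m'}\Div M_a+\frac2{m'}(L_a-L^0_a),\qquad
 \widetilde\WW_a=R_a\nu+\frac2{m'}L_a^0 .
\]
The field $\widetilde\WW_a=\WW_a+\frac2{m'}\Div^0M_a$ is bounded and satisfies $\Div^0\widetilde\WW_a=0$. By \eqref{eq:deltadiv}, $|\Div\widetilde\WW_a|\lesssim\sqrt{e/r}$. Integrate the first term by parts, use \eqref{eq:null} for the second, and use \eqref{eq:Dbound} for the third. This gives
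\[
 \Bigl|\int^*\WW_at_{0,a}\Bigr|\lesssim\sqrt{\VV\EE}+\frac\EE m+o(1).
\]
Together with \eqref{eq:lin1}, this proves the lemma.
\end{proof}

\subsection{The quantitative estimate}
Fix a smooth function $0\le\psi(s)\le1$ that equals $1$ for $s\le1$ and vanishes for $s\ge2$. Let $\bar\ba$ be the Euclidean mean of $\ba$ with respect to $\psi\,d\sigma_\eps$, or $\bar\ba=0$ if this measure vanishes. Left translation acts affinely on the centres. Translating $F_j$ by $\bar\ba^{-1}$ therefore gives
\begin{equation}\label{eq:mean}
 \int\psi\,\ba\,d\sigma_\eps=0 .
\end{equation}
By (S1) these translations are bounded in $j$, and after them $|z|+|t|+|\ba|\lesssim1$ on $\Sigma$. Properties (S2)--(S4) and the preceding lemmas remain valid.

\begin{lemma}[Poincar\'e inequality for the centre]\label{lem:poincare}
Under \eqref{eq:mean}, we have $\VV\lesssim\EE/m+o(1)$.
\end{lemma}
\begin{proof}
Apply (S4) to each coordinate of $\psi\ba$ and add the results. The volume terms vanish by \eqref{eq:mean}.

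On $\{s\le2\}$, the full $g_\eps$-gradients satisfy
\[
 |\nabla\ba|^2\lesssim e+O(\eps^2)(1+e),\qquad|\nabla\omega^\eps|^2\lesssim1+e .
\]
Along $\nu^\perp$ this follows from \eqref{eq:Dbound} and \eqref{eq:modelh}. Along $\eps S_a$ it follows from \eqref{eq:structure} and $|\partial_\omega\ba|\lesssim1$. By \eqref{eq:q} and (S3), for large $j$,
\[
 q+N\hh\ge cm-C\sqrt k\,|\nabla\omega^\eps| .
\]
Since $|\ba|^2e\lesssim e$, we obtain
\begin{equation}\label{eq:poinc1}
 m\int^*\mathbf 1_{\{s\le1\}}|\ba|^2\lesssim\VV+\EE+o(1).
\end{equation}

Next apply \eqref{eq:parts} to $|\ba|^2\chi Z$. By \eqref{eq:modeldiv},
\[
 \Div^0(\chi Z)=\dot\chi+\ell\kappa\chi-ms\chi=-ms\chi+O(k).
\]
With $|\Lambda_2|\le C\sqrt{ke}$ and $|Z\ba|\lesssim\sqrt e$, this gives
\begin{equation}\label{eq:poinc2}
 m\int^*s\chi|\ba|^2\lesssim\VV+\EE+o(1).
\end{equation}
Finally $r^{-1}\le C(\mathbf 1_{\{s\le1\}}+s\chi)$. Adding \eqref{eq:poinc1} and \eqref{eq:poinc2} yields $m\VV\lesssim\VV+\EE+o(1)$. For large $m$, the term $\VV$ on the right is absorbed.
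\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
Translate the sets so that \eqref{eq:mean} holds. Lemmas~\ref{lem:critical}, \ref{lem:linear} and \ref{lem:poincare} give
\[
 \EE\le\frac{C(\log m)^C}{\sqrt m}\,\EE+o(1).
\]
The constant $C$ is absolute. Choose $m_0$ so that the coefficient is at most $1/2$ for $m\ge m_0$, and so that the earlier absorptions hold. Then $\EE=o(1)$, and Lemma~\ref{lem:poincare} gives $\VV=o(1)$. The remaining assertion is \eqref{eq:tail}.
\end{proof}

\section{Stable approximations}\label{sec:selection}
We use two results of Leonardi and Rigot, valid in every Carnot group \cite{LR}. First, the infimum
\[
 I(v)=\inf_{|F|=v}P_H(F)=I(1)v^{(Q-1)/Q}
\]
is positive and attained for every $v>0$. Second, every minimizer agrees almost everywhere with a bounded open set whose boundary has measure zero.

Fix such a minimizer $E$, and put $V=|E|$ and $P=P_H(E)$. After a dilation and a translation, we may assume that $I'(V)=H$ and $0\in\overline E$. Then
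\begin{equation}\label{eq:normalized}
 \frac PV=\frac{QH}{Q-1},\qquad-I''(V)=\frac{H^2}{(Q-1)P}.
\end{equation}

\begin{proposition}[Stable approximation]\label{prop:approx}
There is a stable sequence $(F_j)$ with $|F_j\triangle E|\to0$.
\end{proposition}

The construction follows \cite[Section~3]{CKL1}. Two further points arise here: we need a diameter bound with explicit dependence on the dimension, and the approximations may be singular.

We use the standard cutting inequality. Let $0\le\eps\le1$, with $P_0=P_H$. Let $\varphi$ be Lipschitz for the corresponding distance, with $\sum(X_i\varphi)^2+\eps^2\sum(T_a\varphi)^2\le1$, and put $v(\varrho)=|F\cap\{\varphi>\varrho\}|$. Then, for almost every $\varrho$,
\begin{equation}\label{eq:cut}
 P_\eps(F\cap\{\varphi>\varrho\})+P_\eps(F\cap\{\varphi\le\varrho\})\le P_\eps(F)-2v'(\varrho).
\end{equation}
To prove it, multiply $\mathbf 1_F$ by piecewise linear functions of $\varphi$ that change between $\varrho$ and $\varrho+\delta$, let $\delta\downarrow0$, and use lower semicontinuity.

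\begin{lemma}[Diameter bound]\label{lem:diameter}
On $\overline E$ we have $|z|+|t|\le C\log^2m$.
\end{lemma}
\begin{proof}
Let $\varphi$ be plus or minus the Carnot--Carath\'eodory distance from $0$, and put $x(\varrho)=|E\cap\{\varphi>\varrho\}|/V$. Apply \eqref{eq:cut} with $\eps=0$, and bound both perimeters on the left from below by the profile. Since $P/V\ge m\ge Q/3$, we obtain
\[
 -2x'\ge\frac PV\bigl(x^{1-1/Q}+(1-x)^{1-1/Q}-1\bigr)\ge\frac Q3\bigl(x^{1-1/Q}-x\bigr).
\]
Thus the nondecreasing function $u=1-x^{1/Q}$ satisfies $u'\ge u/6$ while $x>0$. At a median of $\varphi$ we have $u\ge1-2^{-1/Q}\ge1/(2Q)$. Hence $x$ vanishes within distance $6\log(2Q)$ of the median.

Using both signs, the distance from $0$ is at most $L=12\log(2Q)$ on $E$. A horizontal curve of length $L$ starting at $0$ stays in $\{|z|\le L,\ |t|\le L^2\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
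Choose a smooth function $\psi_E$ with $|\psi_E|\le1$ that is positive on $E$ and negative outside $\overline E$. Let $\mathcal O$ be a Euclidean ball containing $\overline E$. For $F\subset\mathcal O$ define
\[
 \mathcal J_j(F)=P_{\eps_j}(F)-I(|F|)+\frac1j\int_{F\triangle E}|\psi_E| .
\]
The last integral equals $\int_E\psi_E-\int_F\psi_E$.

By the approximation theorem for horizontal $BV$ functions \cite{FSSC} and the coarea formula, there are smooth sets $G\Subset\mathcal O$ with $|G\triangle E|$ and $|P_H(G)-P|$ arbitrarily small. Also $P_\eps(G)\to P_H(G)$ as $\eps\to0$. We can therefore choose $\eps_j\le1/j$ with $\inf\mathcal J_j\le j^{-2}$. A minimizer $F_j$ exists by compactness in $BV$. Since $P_{\eps_j}\ge P_H\ge I(|\cdot|)$,
\[
 \int_{F_j\triangle E}|\psi_E|\le\frac1j,\qquad
 I(|F_j|)\le P_H(F_j)\le P_{\eps_j}(F_j)\le I(|F_j|)+j^{-2}.
\]
As $\psi_E\ne0$ almost everywhere, $|F_j\triangle E|\to0$, and both perimeters tend to $P$. With $c_j=-I''(|F_j|)$, property (S2) follows from \eqref{eq:normalized}.

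Let $\varphi$ be the $g_1$-distance from $\overline E$, and put $v(\varrho)=|F_j\cap\{\varphi>\varrho\}|$. Compare $F_j$ with $F_j\cap\{\varphi\le\varrho\}$. Since $I$ is Lipschitz near $V$, inequality \eqref{eq:cut} gives
\[
 I(v)\le-2v'+C_mv .
\]
Because $v(0)\to0$, it follows that $v(\varrho)=0$ for $\varrho\ge C_mv(0)^{1/Q}$. So $F_j$ lies in a neighbourhood of $\overline E$ that shrinks as $j\to\infty$. For large $j$ we have $F_j\Subset\mathcal O$, and Lemma~\ref{lem:diameter} gives the inclusion in (S1).

Fix such a $j$ and put $n=m+k-1$. For competitors $G$ that differ from $F_j$ in a small ball, minimality gives
\[
 P_{\eps_j}(F_j)\le P_{\eps_j}(G)+C_m|F_j\triangle G| .
\]
Thus $F_j$ is an almost minimizer of a smooth Riemannian perimeter. By the regularity theory for such sets \cite[Theorem~1.1]{Simmons}, its boundary is a $C^{1,\alpha}$ hypersurface $\Sigma_j$ outside a compact set of Hausdorff dimension at most $n-7$. Comparison with balls shows that the area in a ball of radius $\varrho$ is $O(\varrho^n)$.

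The first variation shows that $\Sigma_j$ has mean curvature
\[
 \hh_j=I'(|F_j|)+\psi_E/j .
\]
By Schauder theory $\Sigma_j$ is smooth, and (S3) holds. The second variation of $\mathcal J_j$ at its minimum is (S4).

Finally, cover the singular set by finitely many balls whose radii make $\sum\varrho_i^{n-2}$ arbitrarily small. The minimum of the standard cutoffs outside these balls has Dirichlet integral $O(\sum\varrho_i^{n-2})$, as in \cite{MR}. This gives the functions $\psi_i$ in (S1).
\end{proof}

\section{Centre rigidity and sharp isoperimetry}\label{sec:rigidity}

\begin{proposition}[Rigidity of minimizers]\label{prop:rigidity}
Let $m\ge m_0$. Every minimizer normalized by $I'(|E|)=H$ agrees almost everywhere with a left translate of $\Omega$.
\end{proposition}
\begin{proof}
Take the sequence of Proposition~\ref{prop:approx} and translate it as in Proposition~\ref{prop:estimate}. The translations are bounded, so along a subsequence the translated sets converge in $L^1$ to a translate $E'$ of $E$. We keep the notation $F_j$ for them.

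Let $U$ be a bounded open set whose closure does not meet $\partial\Omega$. There is $\varrho>0$ such that $\ba\cdot\partial\Omega$ misses $U$ whenever $|\ba|<\varrho$. By \eqref{eq:centre}, every noncharacteristic point of $\Sigma_j\cap U$ therefore has $|\ba|\ge\varrho$. The characteristic set is null for $\sigma_H$, and $r\le1$. Hence
\[
 P_H(F_j;U)\le\varrho^{-2}\VV+\Bigl(P_H(F_j)-\int^*1\Bigr)=o(1).
\]
The left side does not depend on $R$, so it tends to zero as $j\to\infty$. By lower semicontinuity, $P_H(E';U)=0$.

Thus $X_i\mathbf 1_{E'}=0$ away from $\partial\Omega$ for every $i$. Taking commutators gives $T_a\mathbf 1_{E'}=0$ there as well. So $\mathbf 1_{E'}$ is constant on each of the connected sets $\Omega$ and $\GG\setminus\overline\Omega$. Since $0<|E'|<\infty$, we conclude that $E'=\Omega$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A minimizer exists, and by Proposition~\ref{prop:rigidity} it is a translate of a dilate of $\Omega$. The quotient in \eqref{eq:sharp} is invariant under translations and dilations. Its least value is therefore attained by $\Omega$ and by all its translates and dilates, which proves \eqref{eq:sharp}. A set attaining equality is a minimizer, so Proposition~\ref{prop:rigidity} applies to a suitable dilate of it.
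\end{proof}

\end{document}
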